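\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Isolated singularities with cylindrical tangent cones]{Isolated Special Lagrangian Singularities with Prescribed Cylindrical Tangent Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

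\begin{abstract}
For all $n\geq2$ and $k\geq1$ we construct special Lagrangians in $\C^{n+k}$ with an isolated singularity, connected regular part, and tangent cone $C\times\R^k$. When $n=2$ the cone $C$ is arbitrary, so every singular cylindrical special Lagrangian cone of multiplicity one in $\C^3$ occurs. In general we start from an exact smoothing of $C$, which may be immersed and need not decay to $C$. This gives examples in which the link of $C$ is connected, and shows that stability cannot be omitted from a regularity theorem of Ye.
\end{abstract}

\maketitle

\section{Introduction}

Special Lagrangian submanifolds are calibrated \cite{HL}, and they form one of the main sources of area-minimizing currents in high codimension. Their singularities are studied through tangent cones. After the cones with smooth link, the simplest are the cylinders $C\times\R^k$, where $C\subset\C^n$ has smooth link. Uniqueness of such tangent cones has been proved in several cases by Collins and Li \cite{CL} and by Li \cite{Li}. This paper concerns existence: for which $C$ and $k$ is the cylinder the tangent cone at an isolated singular point around which the submanifold is connected?

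Joyce \cite{Joy} found such singularities in $\C^3$, tangent to a $U(1)$-invariant pair of planes. Adapting a construction of Sz\'ekelyhidi \cite{Sze} for minimal hypersurfaces, Ye \cite[Theorem 1.1]{Ye1} found them for $k=1$ and $n\geq3$, whenever $C$ has a connected, embedded, exact smoothing $L$ of rate $\mu<0$ with $0\notin L$. These assumptions force the link of $C$ to be disconnected. In the other direction, Ye \cite[Corollary 1.5]{Ye2} recently proved Conjecture 1.5 of \cite{Ye1}: if $n\geq 3$ and $C$ is stable with connected link, then a singularity of an exact special Lagrangian with tangent cone $C\times\R^k$ is never isolated.

\subsection{Main results}

Throughout, $C\subset\C^n$, $n\geq2$, is a special Lagrangian cone of phase zero with smooth compact embedded link $\Sigma$, and $C$ is not a plane. We write $\lambda$ for the Liouville form.

\begin{definition}
An \emph{exact smoothing} of $C$ is a special Lagrangian immersion $\phi:L\to\C^n$ of a connected manifold, together with a function $\beta$ satisfying $d\beta=\phi^*\lambda$, with the following property. Outside a compact set, $L$ is the graph of a $1$-form $\alpha$ over $C\cap\{r>R\}$, and $|\nabla^j\alpha|=O(r^{\mu-1-j})$ for all $j$ and some rate $\mu<2$. The \emph{potential} of the smoothing is $g=\frac12\alpha(r\partial_r)-\beta$.
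\end{definition}

Graphs are defined in Section \ref{sec:graphs}, where we also see that $dg=\alpha$. We use two conditions.
\begin{itemize}
\item[(E)] The map $(\phi,\beta):L\to\C^n\times\R$ is injective.
\item[(H)] There are $\kappa\in(0,2]$, $\eta>0$, and smooth homogeneous functions $g_j$ on $C\setminus\{0\}$ of degree $2-j\kappa$, such that
\[
\Bigl|\nabla^i\Bigl(g-\sum_{1\leq j\leq2/\kappa}g_j\Bigr)\Bigr|=O(r^{-\eta-i})\quad\text{for all }i\geq0.
\]
\end{itemize}

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $k\geq1$, and suppose that $C$ has an exact smoothing satisfying \textup{(E)} and \textup{(H)}. Fix an integer $b>\kappa/2$ and put $t(\varrho)=\varrho^{2b/\kappa}$. Then there is an exact special Lagrangian $Y$ in a neighborhood of the origin in $\C^{n+k}$ such that:
\begin{enumerate}
\item $Y\setminus\{0\}$ is smooth, embedded and connected;
\item $C\times\R^k$, with multiplicity one, is the unique tangent cone of $Y$ at $0$;
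\item as $u\to0$ in $\R^k$, the rescalings $t(|u|)^{-1}(Y-(0,u))$ converge to $\phi(L)\times\R^k$, locally smoothly as immersions.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition (E) holds when $\phi$ is an embedding. Condition (H) restricts only the part of $g$ that does not decay. If $\mu<0$, it holds with $\kappa=2$ and $g_1$ locally constant. So Theorem \ref{thm:main} contains the theorem of \cite{Ye1}, without the assumption $0\notin L$ and for every $k$.
\end{remark}

\subsubsection{Cross-sections of dimension two}

For $n=2$ the potential of a smoothing typically grows like $\log r$, and (H) fails. In this case we need no hypothesis at all, but the size of the neck acquires a fractional power of a logarithm.

\begin{theorem}\label{thm:two}
Let $C\subset\C^2$ be any union of $d\geq2$ distinct special Lagrangian planes, and let $k\geq1$. Fix an integer $a\geq2$ and put
\[
t(\varrho)=\varrho^a|\log\varrho|^{-a/(2a-2)}.
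\]
Then there are an exact smoothing of $C$ and an exact special Lagrangian $Y$ near the origin in $\C^{2+k}$ with properties \textup{(1)--(3)}.
\end{theorem}

Every special Lagrangian cone in $\C^2$ is a union of planes. Hence the existence question has a complete answer for cones of multiplicity one in $\C^3$.

\begin{corollary}
Every special Lagrangian cone of multiplicity one in $\C^3$ that is invariant under translation along a line, and is not a plane, is the unique tangent cone at an isolated singularity of an exact special Lagrangian with connected regular part.
\end{corollary}

\subsubsection{Connected links}

Allowing both double points and $\mu>0$ in Theorem \ref{thm:main} produces a new kind of example.

\begin{theorem}\label{thm:conn}
For every even $n\geq4$ there is a cone $C\subset\C^n$ with smooth \emph{connected} link which has an exact smoothing satisfying \textup{(E)} and \textup{(H)}. Consequently, for every $k\geq1$, the cylinder $C\times\R^k$ is the tangent cone at an isolated singularity of an exact special Lagrangian.
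\end{theorem}

Thus the stability assumption in \cite[Conjecture 1.5]{Ye1} and \cite[Corollary 1.5]{Ye2} cannot be removed.

\begin{remark}
Exactness of $L$ is necessary for (3). Indeed, a loop in $L$ gives a continuous family of loops in $Y$ as $u\to0$ along a ray. The period of $\lambda$ on them is constant and equals $t^2(\oint\phi^*\lambda+o(1))$, so $\oint\phi^*\lambda=0$. We do not know whether (H) can be dropped when $n\geq3$, and we do not treat cones of higher multiplicity.
\end{remark}

\subsection{Overview of the construction}

We follow the plan of \cite{Sze,Ye1}. An approximate solution is built that resembles $t(|u|)L$ in each slice near the axis and is a small graph over the cylinder elsewhere. It is then perturbed in doubly weighted spaces. The slices are assembled by Lagrangian suspension, as in \cite{Ye1}. Four further ingredients are needed.
\begin{itemize}
\item The linear theory of \cite{Ye1} uses the spectral gap $(2-n,0)$, which is empty for $n=2$. We replace it by a barrier available on any almost minimal Lagrangian, and work with weights $\rho^{2a}|\log\rho|^{-N}$ for large $N$.
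\item When $\mu>0$, a harmonic function is not accurate enough away from the axis. We solve the nonlinear equation there to finite order, with coefficients polynomial in $u$.
\item When $n=2$, matching the two regions leads to a differential equation in $|\log\rho|$. Its solution gives the exponent in Theorem \ref{thm:two}.
\item The suspension separates the two sheets at a double point of $L$, but by much less than the neck size. A sharper estimate along the axis shows that the perturbation keeps them apart.
\end{itemize}

Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:perturb} the perturbation argument. Section \ref{sec:approx} constructs the approximate solutions and proves Theorems \ref{thm:main} and \ref{thm:two}. Section \ref{sec:conn} proves Theorem \ref{thm:conn}.

\subsection{Notations}
\begin{itemize}
\item We put $m=n+k$ and write points of $\C^n\times\C^k$ as $(z,u+iv)$. Our conventions are $\omega(X,X')=\langle JX,X'\rangle$ and $\lambda_X=\frac12\omega(X,\cdot)$.
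\item For $(x,u)\in C\times\R^k$ we put $r=|x|$, $\rho=(r^2+|u|^2)^{1/2}$ and $s=\log(1/\rho)$. The Laplacian of $(C\setminus\{0\})\times\R^k$ is $\Delta_0$.
\item $\chi$ is a smooth cutoff function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\item $c$ denotes a constant that may change from line to line. We write $\lesssim$ and $\asymp$ for inequalities up to such constants.
\end{itemize}

\section{Preliminary results}\label{sec:prelim}

\subsection{Lagrangian graphs}\label{sec:graphs}

Let $F:M\to\C^m$ be a Lagrangian immersion with Lagrangian angle $\theta$ and cubic form $h=\langle \mathrm{II}(\cdot,\cdot),J\cdot\rangle$. Its mean curvature is $\vec H=J\nabla\theta$. For a tangent vector field $\xi$, expanding $\frac12\omega(F+J\xi,dF+Jd\xi)$ gives
\begin{equation}\label{eq:graph}
(F+J\xi)^*\lambda=F^*\lambda+\tfrac12d\langle F,\xi\rangle-\alpha,\qquad\text{where }\alpha=\xi^\flat-\tfrac12h(\xi,\xi,\cdot).
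\end{equation}
Given $\alpha$ with $|\alpha||h|$ small, the last equation has a unique small solution $\xi$. We call $F+J\xi$ the \emph{graph} of $\alpha$. It is Lagrangian exactly when $\alpha$ is closed.

We write $F_\nu$ for the graph of $d\nu$, which is exact if $F$ is. Its Lagrangian angle is
\begin{equation}\label{eq:angle}
\Theta(\nu)=\theta+\Delta\nu+Q(\nu),
\end{equation}
where $Q$ is a smooth function of $h,\nabla h,\nabla\nu,\nabla^2\nu$ that vanishes to second order in $(\nabla\nu,\nabla^2\nu)$.

On a cone $h(\partial_r,\cdot,\cdot)=0$, so $\langle F,\xi\rangle=\alpha(r\partial_r)$. Therefore \eqref{eq:graph} shows that the potential of an exact graph over $C$ satisfies $dg=\alpha$.

Over $C\times\R^k$, the graph of $dG$ has as $z$-component the graph of $d_xG$ over $C$, and $v=\partial_uG$. Its angle has the form
\[
\Theta(G)=\Psi(\cD_xG,\cD_uG),\quad \cD_xG=(r^{-1}\nabla_xG,\nabla_x^2G),\quad\cD_uG=(\nabla_x\partial_uG,\partial_u^2G).
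\]
Here $\Psi$ also depends on $x/r$, is smooth near zero, vanishes at zero, and has linear part $\Delta_0G$. The angle of the slice is $\Theta_C(G)=\Psi(\cD_xG,0)$.

\subsection{Suspension of a family of smoothings}

The following is the standard Lagrangian suspension. For a family of dilations it is the Lagrangian correction of \cite{Ye1}.

\begin{lemma}\label{lem:susp}
Let $\phi_u:L\to\C^n$ be a smooth family of Lagrangian immersions, with $u$ in an open subset of $\R^k$, and let $\beta_u$ be a smooth family of primitives of $\phi_u^*\lambda$. Put
\[
v=\tfrac12\omega(\phi_u,\partial_u\phi_u)-\partial_u\beta_u.
\]
Then $(\phi_u,u+iv)$ is a Lagrangian immersion on which $\lambda$ has the primitive $\beta_u+\frac12u\cdot v$. Where the $\phi_u$ are graphs over $C$ with potentials $G(\cdot,u)$, this immersion is the graph of $dG$, and the primitive equals $\frac12(r\partial_rG+u\cdot\partial_uG)-G$.
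\end{lemma}

\begin{proof}
The Liouville form of $\C^n$ pulls back to $d\beta_u+v\cdot du$, where $d$ acts on all variables. That of $\C^k$ is $\frac12d(u\cdot v)-v\cdot du$. This proves the first claim.

Since $d\beta_u=\phi_u^*\lambda$ on each slice, $v$ is unaffected by $u$-dependent reparametrizations. So we may take $\phi_u=x+J\xi_u$ with $\xi_u\in T_xC$. Then $\omega(\phi_u,\partial_u\phi_u)=\partial_u\langle x,\xi_u\rangle$. As $G=\frac12\langle x,\xi_u\rangle-\beta_u$ and $\langle x,\xi_u\rangle=r\partial_rG$, we get $v=\partial_uG$ and the stated primitive.
\end{proof}

\subsection{The Poisson equation on the cylinder}

\begin{lemma}\label{lem:model}
Given $a>1$ there is $c_0\geq 2$ with the following property. Let $N\geq2$ and $s_0\geq c_0N$. Let $f$ be a function on $(C\setminus\{0\})\times\R^k$, supported in $\{s\geq s_0\}$, with $|f|\leq\rho^{2a-2}s^{-N}$. Then there is a solution $V$ of $\Delta_0V=f$, linear in $f$, such that
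\[
|V|\lesssim N^{-1}\rho^{2a}s^{1-N}\quad\text{for }s\geq s_0.
\]
The constant is independent of $N$ and $s_0$.
\end{lemma}

\begin{proof}
Let $S$ be the regular part of the link of the cylinder. It has finite volume and is minimal in the sphere. By the Michael--Simon Sobolev inequality \cite{MS}, $W^{1,2}_0(S)\subset L^q(S)$ for some $q>2$. With Rellich's theorem on compact subsets, this makes $W^{1,2}_0(S)\subset L^2(S)$ compact. So the Friedrichs Laplacian has an orthonormal eigenbasis $\psi_i$ with eigenvalues $\gamma_i(\gamma_i+m-2)$, where $0\leq\gamma_i\to\infty$.

We have $\rho^2\Delta_0=\partial_s^2-(m-2)\partial_s+\Delta_S$. Write $\rho^2f=\sum f_i(s)\psi_i$ and define $V=\sum V_i(s)\psi_i$ by
\[
V_i(s)=\frac{-1}{2\gamma_i+m-2}\Bigl(\int_s^\infty e^{(\gamma_i+m-2)(s-s')}f_i(s')\,ds'+\int_{\sigma_i}^se^{-\gamma_i(s-s')}f_i(s')\,ds'\Bigr).
\]
Here $\sigma_i=+\infty$ if $\gamma_i\leq2a$, and $\sigma_i=-\infty$ otherwise.

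Let $2a+\delta_0$ be the least $\gamma_i$ exceeding $2a$. For $s\geq s_0-1$, Minkowski's inequality bounds the $L^2(S)$-norms of $V$, $\partial_sV$ and $\nabla_SV$ by
\[
c\,e^{-2as}\Bigl(\int_s^\infty (s')^{-N}ds'+\int_{\min(s,s_0)}^se^{-\delta_0(s-s')}(s')^{-N}ds'\Bigr).
\]
In the second integral $(s/s')^N\leq e^{N(s-s')/s_0}$. If $c_0\geq2/\delta_0$, the total is therefore at most $c\,e^{-2as}s^{-N}(1+s/N)\lesssim N^{-1}\rho^{2a}s^{1-N}$.

Thus $V$ is a weak solution, and its product with a cutoff in $s$ lies in $W^{1,2}_0$ of the regular part of the cylinder. The Michael--Simon inequality holds in that space. Moser iteration on annuli then gives the pointwise bound, up to the axis.
\end{proof}

\section{Perturbing in weighted spaces}\label{sec:perturb}

\subsection{Approximate solutions}

Fix an exact smoothing satisfying (E), a number $\eta\in(0,\frac12]$, and a function
\[
t(\varrho)=\varrho^a|\log\varrho|^{-a'},\qquad a>1,\quad0\leq a'\leq1.
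\]
From now on $t$ means $t(|u|)$, with $t=0$ at $u=0$.

Take $R$ large. Identify the ends of $L$ with $C\cap\{|y|>R\}$, and extend $|y|$ to a smooth function $L\to[1,\infty)$. Let $M$ be the manifold obtained by gluing
\[
L\times(\R^k\setminus\{0\})\qquad\text{and}\qquad\cU=\{(x,u)\in C\times\R^k:|x|>Rt\}
\]
through $x=ty$. The functions $r,\rho,s$ extend from $\cU$ to $M$ by setting $r=t|y|$. We only use the part of $M$ where $\rho$ is small. Put $\epsilon=\eta/2$ and
\[
T=t(\rho),\qquad\ell=1+\log\frac\rho r,\qquad w=\begin{cases}1&n\geq3,\\(T/r)^\epsilon+(r/\rho)^\epsilon&n=2.\end{cases}
\]
Then $T\lesssim r\leq\rho$, $\rho^a/s\leq T\leq\rho^a$ and $\ell\lesssim s$. For every $n$ we have $(T/r)^\epsilon+(r/\rho)^\epsilon\lesssim w\lesssim1$.

We write $f=\cO(\varpi)$ if the following derivatives of $f$ are $O(\varpi)$ for all $i,j\geq0$:
\begin{itemize}
\item $r^i\rho^j\nabla_x^i\partial_u^jf$ on $\cU$;
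\item $\rho^j\nabla_y^i\partial_u^jf$ for $y$ in any compact subset of $L$.
\end{itemize}
The two conditions are equivalent where both apply. Note that a derivative in $u$ costs only a factor $\rho^{-1}$.

We call $f$ \emph{negligible} if $f=\cO(wr^{-2}\rho^{2a}s^{-N})$ for every $N$. Since $(T/r)^\eta(r/\rho)\leq(T/r)^\epsilon(T/\rho)^\epsilon$ and $a>1$, a function $f$ is negligible if, for some $c$ and every $N$,
\begin{equation}\label{eq:negl}
f=\cO\bigl((T/r)^{2+\eta}(s^c\,r/\rho+s^{-N})\bigr).
\end{equation}

\begin{definition}
An \emph{approximate solution} is an exact Lagrangian immersion $F=(z,u+iv)$ of $M\cap\{\rho<\rho_*\}$, for some $\rho_*>0$, such that:
\begin{itemize}
\item[(A1)] for $y$ in any compact subset of $L$,
\[
z=t\phi(y)+\cO(s^{-1/2}t),\qquad v=-\beta(y)\,\partial_u(t^2)+\cO(s^{-1/2}t^2/\rho);
\]
\item[(A2)] on $\cU$, $F$ is the graph of $dG$ with $G=\cO(r^2(T/r)^\eta)$;
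\item[(A3)] the Lagrangian angle $\theta$ is negligible.
\end{itemize}
\end{definition}

Fix an approximate solution, and let $p_i\in M$ with $\rho(p_i)\to0$. By (A1) and (A2), a subsequence of the maps
\begin{equation}\label{eq:blow}
r(p_i)^{-1}\bigl(F-(0,u(p_i))\bigr)
\end{equation}
converges smoothly on compact sets. The limit is the inclusion of $(C\setminus\{0\})\times\R^k$ if $r/T\to\infty$ along the subsequence, and a dilate of $\phi\times\mathrm{id}$ otherwise. Hence $F$ has bounded geometry at scale $r$. Moreover, as $\rho\to0$,
\begin{equation}\label{eq:geom}
r^2\asymp|z|^2+T^2,\qquad|F|/\rho\to1,\qquad\operatorname{vol}\{\rho\leq\varrho,\ r\leq\delta\varrho\}\lesssim\delta^n\varrho^m.
\end{equation}

\subsection{Weighted H\"older spaces}

Let $B_p$ be the intrinsic ball about $p$ whose radius is a small fixed multiple of $r(p)$. For a small $\rho_0$ and a weight $\varpi$, set
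\[
\|f\|_{j,\varpi}=\sup_{\rho(p)\leq8\rho_0}\varpi(p)^{-1}\|f\|_{C^{j,1/2}(B_p)},
\]
where the metric on $B_p$ is rescaled by $r(p)^{-2}$. Given $N\geq5$, put
\[
\cE=\rho^{2a}s^{-N},\qquad\|f\|=\|f\|_{1,\,w\cE/r^2}.
\]
We always assume that $s_0=\log(1/16\rho_0)$ is at least $c_0N$. Then $\cE$ varies on dyadic annuli by a factor that is bounded independently of $N$.

\subsection{Inverting the Laplacian}

\begin{lemma}\label{lem:barrier}
Let $\Omega_\varrho=\{\varrho/8<\rho<8\varrho\}$ with $\varrho$ small. If $f=0$ on $\partial\Omega_\varrho$ and $|\Delta f|\leq wr^{-2}$, then $|f|\lesssim\ell$. The same holds for any Lagrangian immersion of $\overline\Omega_\varrho$ with $r^2\asymp|z|^2+T^2$ and $r|\vec H|=o(w)$.
\end{lemma}

\begin{proof}
By (A3), $r|\vec H|=o(w)$ holds for $F$. The projection onto $\C^n$ commutes with $J$, so its trace on a Lagrangian plane is $n$. Hence $\Delta|z|^2=2n+2\langle z,\vec H\rangle$.

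Put $\sigma=(|z|^2+t(\varrho)^2)^{1/2}\asymp r$ and $\gamma=1-|\nabla\sigma|^2\in[0,1]$. Then
\[
\sigma^2\Delta\log\sigma=n-2+2\gamma+\langle z,\vec H\rangle.
\]
For $n\geq3$ this is at least $\frac12$, and the maximum principle proves the lemma.

For $n=2$ let $\tilde w=(t(\varrho)/\sigma)^\epsilon+(\sigma/\varrho)^\epsilon\asymp w$, and let $c_1$ be an upper bound for $\tilde w$. From
\[
\sigma^{2\mp\epsilon}\Delta\sigma^{\pm\epsilon}=\pm\epsilon\bigl(2\gamma+\langle z,\vec H\rangle\bigr)+\epsilon^2(1-\gamma)
\]
we get $\sigma^2\Delta\tilde w\geq\tilde w(\epsilon^2-3\gamma-|\langle z,\vec H\rangle|)$. Therefore
\[
\sigma^2\Delta(\tilde w+2c_1\log\sigma)\geq\epsilon^2\tilde w-3c_1|\langle z,\vec H\rangle|\geq\tfrac12\epsilon^2\tilde w,
\]
and the maximum principle applies again.
\end{proof}

\begin{proposition}\label{prop:inverse}
Given $\epsilon_0>0$ there is $N\geq5$ such that the following holds for all small $\rho_0$. There is a linear operator $\cP$, defined on functions supported in $\{\rho\leq\rho_0\}$ with $\|f\|<\infty$, such that
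\[
\|\cP f\|_{3,s\cE}\leq c\|f\|,\qquad\|f-\Delta\cP f\|\leq\epsilon_0\|f\|.
\]
The constant $c$ is independent of $\rho_0$.
\end{proposition}

\begin{proof}
Let $\|f\|\leq1$. No constant in this proof depends on $N$ or $\rho_0$.

\emph{Step 1: moving the source away from the axis.}
Let $\chi_j(\rho)$ be a dyadic partition of unity, with $\chi_j$ supported in $[2^{-j-1},2^{-j+1}]$. Let $\tilde\chi_j$ be dyadic cutoffs equal to $1$ there and supported in $[2^{-j-2},2^{-j+2}]$. Solve $\Delta\nu_j=\chi_jf$ on $\Omega_{2^{-j}}$ with zero boundary values, and put $\nu'=\sum\tilde\chi_j\nu_j$.

Lemma \ref{lem:barrier} and the Schauder estimates give $\|\nu'\|_{3,\ell\cE}\lesssim1$. Since $|\nabla^i\tilde\chi_j|\lesssim\rho^{-1}r^{1-i}$ for $i\geq1$, they also show that
\[
f_1=f-\Delta\nu'=-\sum[\Delta,\tilde\chi_j]\nu_j\quad\text{satisfies}\quad\|f_1\|_{1,\,\ell\cE/r\rho}\lesssim1.
\]
For small $\delta>0$ write $f_1=f_2+f_3$, where $f_3=\chi(r/\delta\rho)f_1$. As $\ell r/\rho\lesssim(r/\rho)^{1/2}w$, we have $\|f_3\|\leq c\delta^{1/2}$.

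\emph{Step 2: solving on the cylinder.}
The function $f_2$ is supported in $\{r\geq\delta\rho\}$, which lies in $\cU$ when $\rho_0$ is small. Put $\cE'=s\cE/N$. Lemma \ref{lem:model} and the Schauder estimates give a solution of $\Delta_0V=f_2$ with $\|V\|_{3,\cE'}\leq c_\delta$ on $\cU$. We also have
\[
\|r\nabla V\|_{2,w\cE'}\leq c_\delta.
\]
For $n\geq3$ this is nothing new. For $n=2$ the cylinder is a union of planes. On each of them $V$ is bounded and harmonic in $\{0<r<\delta\rho\}$, so it extends harmonically across the axis. Its derivatives are then controlled at scale $\delta\rho$, which gains a factor $r/\rho\lesssim w$.

\emph{Step 3: returning to $M$.}
We use the logarithmic cutoff
\[
\Xi=\bigl(1-\chi(r/2RT)\bigr)\frac{\log(r/T)}{\log(\rho/T)},
\]
which is supported in $\cU$. Note that $\log(\rho/T)\asymp s$ and $\Delta_0\log r=(n-2)r^{-2}$. Note also that $w\asymp1$ where $r\asymp T$. It follows that, on the support of $\Xi$,
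\[
\Xi=\cO\bigl(s^{-1}\log(r/T)\bigr),\qquad r\nabla\Xi=\cO(s^{-1}),\qquad r^2\Delta_0\Xi=\cO(w/s).
\]
On the support of $f_2$ we have $\Xi-1=\cO(\ell/s)$. Now
\[
\Delta(\Xi V)-f_2=(\Delta-\Delta_0)(\Xi V)+(\Xi-1)f_2+2\nabla\Xi\cdot\nabla V+V\Delta_0\Xi.
\]
By (A2), the coefficients of $\Delta-\Delta_0$ at scale $r$ are $\cO((T/r)^\eta)$, and $(T/r)^\eta\log(r/T)\lesssim w$. Hence each of the four terms is bounded, in $C^{1,1/2}$ at scale $r$, by
\[
c_\delta\,\frac{w\cE'}{sr^2}=\frac{c_\delta}N\cdot\frac{w\cE}{r^2}.
\]

Set $\cP f=\nu'+\Xi V$. Then $\|\cP f\|_{3,s\cE}\leq c_\delta$ and $\|f-\Delta\cP f\|\leq c\delta^{1/2}+c_\delta/N$. Choose first $\delta$ and then $N$.
\end{proof}

\subsection{The perturbation}

\begin{proposition}\label{prop:pert}
If an approximate solution exists, then there is an exact special Lagrangian $Y$ with properties \textup{(1)--(3)} of Theorem \ref{thm:main}.
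\end{proposition}

\begin{proof}
\emph{Step 1: solving the equation.}
Let $\chi_*=\chi(2\rho/\rho_0)$. Multiplication by $\chi_*$ is bounded uniformly in $\rho_0$. On the functions supported in $\{\rho\leq\rho_0\}$ with $\|f\|\leq1$, consider the map
\[
f\longmapsto\chi_*\bigl(f-\Theta(\cP f)\bigr)=\chi_*\bigl((f-\Delta\cP f)-\theta-Q(\cP f)\bigr).
\]
Choose $\epsilon_0$, and with it $N$, so that the linear term has norm at most $\frac14$. By (A3) with exponent $N+1$, $\|\chi_*\theta\|\to0$ as $\rho_0\to0$. Next,
\[
\frac{s\cE}{r^2}\leq s^{3-N}\Bigl(\frac Tr\Bigr)^2,\qquad\Bigl(\frac{s\cE}{r^2}\Bigr)^2\lesssim s^{4-N}\frac{w\cE}{r^2}.
\]
Together with \eqref{eq:angle} and bounded geometry, this gives
\[
\|Q(\cP f)-Q(\cP f')\|\lesssim s_0^{4-N}\|f-f'\|.
\]
For small $\rho_0$ the map is thus a contraction of the unit ball. Let $f$ be its fixed point and $\nu=\cP f$. Then $F_\nu$ is exact and special Lagrangian on $\{\rho<\rho_0/2\}$, and it is smooth by elliptic regularity.

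Since $\|\nu\|_{3,s\cE}\lesssim1$, the difference $r^{-1}(F_\nu-F)$ tends to zero in $C^2$ at scale $r$. So $F_\nu$ has the same limits \eqref{eq:blow} as $F$, and it satisfies \eqref{eq:geom}.

\emph{Step 2: an estimate along the axis.}
Let $\tilde v$ be the $v$-component of $F_\nu$. We claim that
\begin{equation}\label{eq:v}
|\tilde v-v|\lesssim s^2\cE/\rho\leq s^{4-N}T^2/\rho.
\end{equation}
So far we only know that $|\tilde v-v|\lesssim s\cE/r$.

Let $\tilde\Delta$ be the Laplacian of $F_\nu$, so that $\tilde\Delta\tilde v=0$. From $\vec H=J\nabla\theta$ we get $\Delta v_i=\langle\nabla\theta,\nabla u_i\rangle$. By (A1) and (A2), $\nabla u_i$ differs from the coordinate field $\partial_{u_i}$ by a vector of length $O(r/\rho)$. Hence (A3) gives $|\Delta v|\lesssim w\cE/(r^2\rho)$.

Also $v=\cO(r^2(T/r)^\eta/\rho)$, and the two induced metrics differ by $O(s\cE/r^2)$ in $C^1$ at scale $r$. Therefore
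\[
|\tilde\Delta(\tilde v-v)|\leq|\Delta v|+|(\tilde\Delta-\Delta)v|\lesssim\frac{s\cE}{\rho}\cdot\frac w{r^2}.
\]
On $\Omega_\varrho$ write $\tilde v-v=v'+v''$, where $v'$ vanishes on the boundary and $\tilde\Delta v''=0$. Lemma \ref{lem:barrier}, applied to $F_\nu$, gives $|v'|\lesssim s^2\cE/\rho$.

At a point with $\rho=\varrho$, apply the mean value inequality on the minimal immersion $F_\nu$, in a ball of radius $\varrho/2$. It gives
\[
|v''|\lesssim\varrho^{-m}\int_{\Omega_\varrho}|v''|\lesssim\frac{s^2\cE}\varrho+s\cE\varrho^{-m}\int_{\Omega_\varrho}\frac1r\lesssim\frac{s^2\cE}\varrho.
\]
The last step uses the volume bound in \eqref{eq:geom} and $n\geq2$. This proves \eqref{eq:v}.

\emph{Step 3: embeddedness.}
Suppose that $F_\nu(p_i)=F_\nu(p_i')$, with $p_i\neq p_i'$ and $\rho(p_i)\to0$. By \eqref{eq:geom}, $r(p_i)\asymp r(p_i')$. By Step 1, $|u(p_i)-u(p_i')|=o(r(p_i))$. So both points stay in a compact part of the domain of the limit \eqref{eq:blow}.

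That limit cannot be an embedding. Hence, along a subsequence, $p_i=(y_i,u_i)$ and $p_i'=(y_i',u_i')$ with $y_i\to y$, $y_i'\to y'$ and $\phi(y)=\phi(y')$. We have $y\neq y'$ because the limit is an immersion. Thus $\beta(y)\neq\beta(y')$ by (E). Now (A1), \eqref{eq:v} and $|u_i-u_i'|=o(t)$ give
\[
0=\tilde v(p_i')-\tilde v(p_i)=\bigl(\beta(y)-\beta(y')\bigr)\,\partial_u(t^2)+o(t^2/\rho).
\]
This is impossible, since $|\partial_u(t^2)|\asymp t^2/\rho$. So $F_\nu$ is injective on $\{\rho\leq\rho_1\}$ for some $\rho_1>0$.

\emph{Step 4: conclusion.}
Let $Y=F_\nu(\{\rho<\rho_1\})\cup\{0\}$. It is closed in a neighborhood of the origin, and embedded away from $0$.

The set $\{\rho<\rho_1\}$ is connected. Indeed, its slices over small $u\neq0$ are large sublevel sets of $|y|$ in $L$, which are connected. These slices are joined to one another, and to the slice $u=0$, inside $\cU$. Any other point reaches them by shrinking $|u|$ with $y$ fixed. This proves (1).

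By (A2) and Step 1, $\varrho^{-1}Y$ converges to the cylinder with multiplicity one away from the axis. By \eqref{eq:geom} no mass concentrates on the axis, which proves (2). Finally, (3) follows from (A1), Step 1 and elliptic regularity.
\end{proof}

\section{Constructing the approximate solution}\label{sec:approx}

\subsection{General picture}

Both constructions have an inner and an outer piece. The inner piece is the suspension of a smooth family of special Lagrangian immersions $\phi_u:L\to\C^n$ with primitives $\beta_u$, defined for small $u\neq0$. We assume that, on compact subsets of $L$,
\begin{equation}\label{eq:slices}
\phi_u=t\bigl(\phi+\cO(s^{-1/2})\bigr),\qquad\beta_u=t^2\bigl(\beta+\cO(s^{-1/2})\bigr).
\end{equation}
We also assume that, for $|y|>R$, the point $\phi_u(y)$ lies over $x=ty$ in a graph over $C$ with potential $G_0(\cdot,u)$. The outer piece is the graph of $d\varphi$, for a function $\varphi$ on $\cU$.

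\begin{lemma}\label{lem:glue}
Suppose that on $\cU\cap\{r\leq2|u|\}$ we can write $G_0=\varphi_0+E$ and $\varphi=\varphi_0+\varphi'$, and that:
\begin{enumerate}
\item[(i)] $r^{-2}\varphi_0=\cO((T/r)^\eta)$, $r^{-2}E=\cO((T/r)^{2+\eta})$, and $r^{-2}\varphi'=\cO((T/r)^\eta s^{-N})$ for every $N$;
\item[(ii)] $\Theta(\varphi)-\Theta_C(\varphi_0)$ is negligible on $\{r\leq|u|\}$;
\item[(iii)] on $\{r\geq|u|\}$, $r^{-2}\varphi=\cO((T/r)^\eta)$ and $\Theta(\varphi)$ is negligible.
\end{enumerate}
Then an approximate solution exists.
\end{lemma}

\begin{proof}
We have $T/r\leq2/R$ on $\cU$ when $\rho$ is small. So, after increasing $R$, all the arguments of $\Psi$ below are small. Put
\[
G=\varphi+\chi(r/|u|)\,E-\chi(r/2Rt)\,\varphi'.
\]
Both cutoffs are $\cO(1)$, and $G=G_0$ for $r\leq2Rt$. By Lemma \ref{lem:susp}, the graph of $dG$ and the suspension fit together to form an exact Lagrangian immersion $F$. Conditions (A1) and (A2) follow from \eqref{eq:slices}, (i) and (iii). We check (A3) in three regions.

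Where $r\leq4Rt$, the tangent planes of $F$ differ by $\cO(t/\rho+s^{-N})$ from those of the special Lagrangian $\phi_u(L)\times\R^k$. This is of the form \eqref{eq:negl}.

Where $4Rt\leq r\leq|u|$, we have $G=\varphi+E$ and $\Theta_C(\varphi_0+E)=0$. Put
\[
\mathbf a=(\cD_x\varphi_0,0),\qquad\mathbf b=(\cD_x\varphi',\cD_u\varphi),\qquad\Phi(\mathbf a,\mathbf b)=\Psi(\mathbf a+\mathbf b)-\Psi(\mathbf a).
\]
Then
\[
\theta=\Phi\bigl(\mathbf a+(\cD_xE,0),\ \mathbf b+(0,\cD_uE)\bigr),\qquad\Phi(\mathbf a,\mathbf b)=\Theta(\varphi)-\Theta_C(\varphi_0).
\]
By (i),
\[
\mathbf b=\cO(r/\rho+s^{-N}),\quad\cD_xE=\cO\bigl((T/r)^{2+\eta}\bigr),\quad\cD_uE=\cO\bigl((T/r)^{2+\eta}r/\rho\bigr).
\]
Since $\Phi(\cdot,0)=0$, the difference $\theta-\Phi(\mathbf a,\mathbf b)$ is of the form \eqref{eq:negl}. Now apply (ii).

Where $r\geq|u|$, we have $r\asymp\rho$ and $\theta=\Theta(\varphi)+\cO((T/r)^{2+\eta})$. This is negligible by (iii) and \eqref{eq:negl}.
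\end{proof}

\subsection{Polynomial necks}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $a=2b/\kappa$, $a'=0$, $\phi_u=t\phi$ and $\beta_u=t^2\beta$. Let $j_0=\lfloor2/\kappa\rfloor$. Decrease the number $\eta$ in (H) so that $2\eta\leq\min(1,\kappa)$ and $2+\eta\leq(j_0+1)\kappa$. Then $G_0=t^2g(x/t)=\varphi_0+E$, where
\[
\varphi_0=\sum_{j=1}^{j_0}|u|^{2bj}g_j(x)
\]
is a polynomial in $u$. By (H), $\varphi_0$ and $E$ satisfy (i).

For integers $j\geq1$ and $l\geq0$, let $\cA_j^l$ be the span of the functions
\[
\pi(u)\,r^{2-j\kappa+l}(\log r)^i\,\psi(x/r).
\]
Here $\pi$ is a homogeneous polynomial of degree $2bj-l$, $i\geq0$ is an integer, and $\psi\in C^\infty(\Sigma)$. Thus $\cA_j^l=0$ for $l>2bj$. Since $T^\kappa=\rho^{2b}$, the elements of $\cA_j^l$ are
\[
\cO\bigl(r^2(T/r)^{j\kappa}(r/\rho)^ls^c\bigr).
\]
Put $\cA_j^+=\sum_{l\geq1}\cA_j^l$.

The operator $\Delta_C$ maps $\cA_j^l$ onto $r^{-2}\cA_j^l$. To see this, let $\gamma=2-j\kappa+l$, and split $\psi$ along the kernel of $\Delta_\Sigma+\gamma(\gamma+n-2)$ and its orthogonal complement. On the complement, argue by induction on $i$. On the kernel the equation is an Euler equation in $r$, solved by raising the power of $\log r$. Next, $\Delta_u$ maps $\cA_j^l$ into $r^{-2}\cA_j^{l+2}$. By downward induction on $l$, the operator $\Delta_0$ maps $\cA_j^+$ onto $r^{-2}\cA_j^+$.

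We look for $\varphi'=\sum_{j=1}^{j_0}\varphi_j'$ with $\varphi_j'\in\cA_j^+$, and put $\varphi=\varphi_0+\varphi'$. Any such $\varphi'$ satisfies (i), because
\[
(T/r)^\kappa(r/\rho)\lesssim(T/r)^\eta(T/\rho)^\eta.
\]
Expand $\Phi(\mathbf a,\mathbf b)$, defined in the proof of Lemma \ref{lem:glue}, by Taylor's formula to order $j_0$. The indices $j$ and $l$ add under multiplication. Every term, including the remainder, contains a factor $\mathbf b$, and all terms of $\mathbf b$ have $l\geq1$. Hence, on all of $\cU$,
\[
\Theta(\varphi)-\Theta_C(\varphi_0)=\sum_{j=1}^{j_0}(\Delta_0\varphi_j'+e_j)+\cO\bigl((T/r)^{2+\eta}s^c\,r/\rho\bigr),
\]
where $e_j\in r^{-2}\cA_j^+$ depends only on $\varphi_0,\varphi_1',\dots,\varphi_{j-1}'$. Solve $\Delta_0\varphi_j'=-e_j$ successively. By \eqref{eq:negl}, the left side is then negligible on $\cU$, which gives (ii).

Taylor's formula also gives
\[
\Theta_C(\varphi_0)=\sum_{j=1}^{j_0}|u|^{2bj}\psi_j(x)+\cO\bigl((T/r)^{2+\eta}\bigr),
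\]
with $\psi_j$ homogeneous of degree $-j\kappa\geq-2$. On the other hand, $\Theta_C(g)=0$ and (H) imply $\Theta_C(\sum g_j)=O(r^{-2-\eta})$ as $r\to\infty$. So all the $\psi_j$ vanish, and (iii) follows. Lemma \ref{lem:glue} and Proposition \ref{prop:pert} complete the proof.
\end{proof}

\subsection{Exact smoothings of unions of planes in $\C^2$}\label{sec:curves}

Write $z_j=x_j+iy_j$ and put $Z=x_1+ix_2$, $W=y_1-iy_2$. Then
\[
dZ\wedge dW=\omega-i\operatorname{Im}(dz_1\wedge dz_2),\qquad\lambda=\tfrac12\re(Z\,dW-W\,dZ).
\]
The special Lagrangian surfaces are the holomorphic curves in the coordinates $(Z,W)$ \cite{HL}. After a rotation, $C$ is the union of the lines $P_i=\{W=c_iZ\}$, $1\leq i\leq d$.

Let $\R^d_0=\{q\in\R^d:\sum q_i=0\}$ and $\zeta=W/Z$. For $q\in\R_0^d$ with all $q_i\neq0$, the form
\[
\vartheta_q=\sum_iq_i\frac{d\zeta}{\zeta-c_i}
\]
has $d-2$ zeros on $\PP^1$. Suppose that they are simple. In the blow-up of $\C^2$ at the origin, consider the curve
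\[
L_q=\{Z^2d\zeta=\vartheta_q\}.
\]
It is a smooth double cover of $\PP^1\setminus\{c_i\}$, branched at the zeros of $\vartheta_q$. It is connected, since the monodromy around each $c_i$ is nontrivial.

At a branch point the fiber coordinate is a local parameter. So the projection $L_q\to\C^2$ is an immersion. It is injective except that all the branch points are sent to the origin. As $\lambda=\frac12\re(Z^2d\zeta)$, the immersion is exact, with primitive
\[
\beta^q=\tfrac12\sum_iq_i\log|\zeta-c_i|.
\]

\begin{lemma}\label{lem:curves}
There is $q^0\in\R^d_0$, with nonzero entries, such that $\vartheta_{q^0}$ has simple zeros and $L_{q^0}$ satisfies \textup{(E)}.
\end{lemma}

\begin{proof}
Take $q_1=1$ and $q_2,\dots,q_{d-1}$ small and positive. By Rouch\'e's theorem, $\vartheta_q$ has one zero $\zeta_j$ near $c_j$ for each $2\leq j\leq d-1$. These are all its zeros, so they are simple. They are critical points of $\beta^q$.

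Let $j\neq l$, and vary $q_j$ with $q_d$ compensating. The derivative of $\beta^q(\zeta_j)-\beta^q(\zeta_l)$ is $\frac12\log|\zeta_j-c_j|+O(1)$, which is nonzero. So the values $\beta^q(\zeta_j)$ are distinct for generic such $q$.
\end{proof}

On the end at $c_i$ we have $\zeta-c_i=q_iZ^{-2}(1+O(Z^{-2}))$, with a convergent expansion that depends smoothly on $q$. So this end is a graph of rate $0$ over $P_i$, and on it
\[
\beta^q=-q_i\log r+\tfrac12q_i\log|q_i|+(\text{linear in }q)+O(r^{-2}).
\]
The potential solves $\frac12r\partial_rg-g=\beta$, so $g(x)=-2\int_1^\infty\beta(\varrho x)\varrho^{-3}d\varrho$. Hence, on $P_i$ and with all derivatives,
\begin{equation}\label{eq:gq}
g^q=q_i\log r+B_i(q)+O(r^{-2}),\qquad B_i(q)=-\tfrac12q_i\log|q_i|+(\text{linear in }q).
\end{equation}
We add the constant $\frac1d\sum_iB_i(q)$ to $\beta^q$. This replaces $B=(B_i)$ by its orthogonal projection to $\R^d_0$, which we again call $B$. It satisfies
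\begin{equation}\label{eq:B}
B(\varrho^2q)=\varrho^2\bigl(B(q)-q\log\varrho\bigr).
\end{equation}
Let $L=L_{q^0}$. For $q$ near $q^0$, choose parametrizations $\phi^q:L\to\C^2$ of $L_q$ that are smooth in $q$ and equal to the graph parametrizations on the ends.

\subsection{Logarithmic necks}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Take $a'=a/(2a-2)$, $\eta=\frac12$ and $\gamma=1/(a-1)$.

\emph{Step 1: homogeneous harmonic functions.}
Put $\tau=|u|^2/\rho^2$. For $\nu\in\C$ near $0$, let $A_1=-a-\nu/2$ and $A_2=a+(\nu+k)/2$. The function $\rho^{2a+\nu}h(\tau)$ is harmonic on $(\R^2\setminus\{0\})\times\R^k$ exactly when $h$ solves the hypergeometric equation with parameters $(A_1,A_2;k/2)$. We use the solution
\[
h_\nu(\tau)=-\frac{\nu\,\Gamma(A_1)\Gamma(A_2)}{2\,\Gamma(k/2)}\;{}_2F_1(A_1,A_2;k/2;\tau),
\]
which is smooth at $\tau=0$ and holomorphic in $\nu$. Since $A_1+A_2=k/2$, formula 15.3.10 of \cite{AS} gives, near $\tau=1$ and with $\psi=\Gamma'/\Gamma$,
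\[
h_\nu=\frac\nu2\sum_{j\geq0}\frac{(A_1)_j(A_2)_j}{(j!)^2}\Bigl(2\log\frac r\rho+\psi(A_1+j)+\psi(A_2+j)-2\psi(j+1)\Bigr)(1-\tau)^j.
\]
As $a$ is an integer, $\nu\psi(A_1)\to2$ when $\nu\to0$. Thus we can write
\[
h_\nu=U_\nu(\tau)\log(r/\rho)+V_\nu(\tau),\qquad U_\nu(1)=\nu,\quad V_\nu(1)=1+O(\nu),
\]
with $U_\nu,V_\nu$ smooth on $[0,1]$ and holomorphic in $\nu$.

\emph{Step 2: the matching equation.}
Consider formal series
\[
f=\sum_{j\geq0}s^{-\gamma-j}\pi_j(\log s),
\]
where the $\pi_j$ are polynomials with values in $\R^d_0$. The operator $D=\rho\partial_\rho=-\partial_s$ raises the index $j$ by one. So we may substitute $D$ for $\nu$ in the Taylor series of $h_\nu$, $U_\nu$ and $V_\nu$. The series $\rho^{2a}h_Df$ is formally harmonic, because $\rho^{2a+\nu}h_\nu$ is harmonic for all $\nu$.

We solve
\begin{equation}\label{eq:match}
V_D(1)f-(a-1)s\,Df=B(Df)
\end{equation}
with $\pi_0=(a-1)q^0$. This choice gives $Df=q^0s^{-\gamma-1}+\cdots$. Since the entries of $q^0$ are nonzero, $B(Df)$ is again a series of the above form. Rewrite \eqref{eq:match} as
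\[
f+(a-1)s\,\partial_sf=B(Df)-(V_D(1)-1)f.
\]
The coefficient of $s^{-\gamma-j}$ on the left is $(a-1)(\pi_j'-j\pi_j)$. On the right it vanishes for $j=0$, and for $j\geq1$ it depends only on $\pi_0,\dots,\pi_{j-1}$. As $\pi\mapsto\pi'-j\pi$ is invertible on polynomials for $j\geq1$, there is a formal solution $f$.

\emph{Step 3: summation.}
By Borel's lemma, choose smooth $\R_0^d$-valued functions $U(s,\tau)$ and $V(s,\tau)$, $0\leq\tau\leq1$, whose asymptotic expansions as $s\to\infty$, with all derivatives, are $U_Df$ and $V_Df$. On $P_i\times\R^k$, let $\varphi$ be the $i$-th component of
\[
\rho^{2a}\bigl(U(s,\tau)\log(r/\rho)+V(s,\tau)\bigr).
\]
For a function $A$ of $(r^2,u)$ we have $\Delta_0(A\log r)=\log r\,\Delta_0A+2r^{-1}\partial_rA$. The operator $\rho^2r^{-1}\partial_r$ acts on functions of $(s,\tau)$ with smooth bounded coefficients. So, truncating the expansions at high order and using formal harmonicity, we obtain
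\[
\Delta_0\varphi=\cO(\rho^{2a-2}\ell s^{-N})\quad\text{for every }N.
\]
In particular $\Delta_0\varphi$ is negligible.

\emph{Step 4: the slices.}
Let $s_u=\log(1/|u|)$, and let $U_0,V_0$ be the values of $U,V$ at $(s_u,1)$. Put
\[
q=|u|^{2a}U_0,\qquad\hat q=q/t^2.
\]
Since $t^2=|u|^{2a}s_u^{-\gamma-1}$ and $U_0$ has the expansion $Df$, we have $\hat q=q^0+\cO(s^{-1/2})$. Thus $\phi_u=t\phi^{\hat q}$ and $\beta_u=t^2\beta^{\hat q}$ satisfy \eqref{eq:slices}.

By \eqref{eq:gq} and \eqref{eq:B}, on $\{r\leq2|u|\}$ we have $G_0=\varphi_0+E$ with
\[
\varphi_0=q\log r+B(q)=\cO\bigl(T^2\log(r/T)\bigr),\qquad E=\cO(T^4r^{-2}).
\]
Here and below we take $i$-th components on $P_i\times\R^k$. In the same region,
\[
\varphi=|u|^{2a}\bigl(U_0\log r+s_uU_0+V_0\bigr)+\cO(\rho^{2a-2}r^2\ell).
\]
By \eqref{eq:B}, $B(q)=|u|^{2a}(B(U_0)+as_uU_0)$. Hence
\[
\varphi'=\varphi-\varphi_0=|u|^{2a}\bigl(V_0-(a-1)s_uU_0-B(U_0)\bigr)+\cO(\rho^{2a-2}r^2\ell).
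\]
The bracket is $\cO(s^{-N})$ for every $N$, by \eqref{eq:match}. Since $\rho^{2a}\leq s^2T^2$, it follows that for every $N$
\[
r^{-2}\varphi'=\cO\bigl((T/r)^2(s^3r^2/\rho^2+s^{-N})\bigr).
\]
This proves (i).

For (ii), note that $\Delta_C\varphi_0=0$. So $\Theta(\varphi)-\Theta_C(\varphi_0)-\Delta_0\varphi$ is at least quadratic in $(\mathbf a,\mathbf b)$, and it vanishes when $\mathbf b=0$. Here
\[
\mathbf a=\cO\bigl(s(T/r)^2\bigr),\qquad\mathbf b=\cO\bigl((T/r)^2(s^3r/\rho+s^{-N})\bigr).
\]
So this difference is of the form \eqref{eq:negl}, and (ii) follows.

On $\{r\geq|u|\}$ we have $\varphi=\cO(\rho^{2a})$ and $\Theta(\varphi)=\Delta_0\varphi+\cO(\rho^{4a-4})$, which gives (iii). Lemmas \ref{lem:glue} and \ref{lem:curves} and Proposition \ref{prop:pert} complete the proof.
\end{proof}

\section{Examples with connected link}\label{sec:conn}

Buczy\'nski \cite{Buc} obtains smooth complex Legendrian varieties by symplectic reduction along a hyperplane. We apply his construction to the product of a line and a quadric, and obtain a smoothing by moving the hyperplane off the origin.

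\begin{proof}[Proof of Theorem \ref{thm:conn}]
Write $n=2l-2$ with $l\geq3$. On $\C^2\otimes\C^l$ consider the complex symplectic form
\[
\omega_\C(f\otimes e,f'\otimes e')=\det(f,f')\,e\cdot e',
\]
where $e\cdot e'=\sum e_je_j'$. Let $\hat C=\{f\otimes e:e\cdot e=0\}$. This is the cone over $\PP^1\times Q$, where $Q$ is a smooth quadric of dimension $l-2$. Its tangent space at $f\otimes e\neq0$ is
\[
\{f'\otimes e+f\otimes e':e\cdot e'=0\},
\]
which is Lagrangian.

Choose $E_\pm=f_\pm\otimes e_\pm\in\hat C$ with $\det(f_+,f_-)=e_+\cdot e_-=1$, and put $E=E_++E_-$. This tensor has rank two, so $E\notin\hat C$. The bilinear form is nondegenerate on the plane $\Pi$ spanned by $e_\pm$, and the only null lines in $\Pi$ are $\C e_\pm$. Two facts follow.
\begin{enumerate}
\item[(a)] $E$ is nowhere tangent to $\hat C\setminus\{0\}$. For if $E=f'\otimes e+f\otimes e'$ as above, then $e,e'$ span $\Pi$ and $e$ is orthogonal to $\Pi$.
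\item[(b)] If distinct points of $\hat C$ differ by a multiple of $E$, then they are $cE_+$ and $-cE_-$ for some $c\neq0$. For their second factors are null vectors that span $\Pi$.
\end{enumerate}

Take linear coordinates with $\omega_\C=\sum_{j=0}^{l-1}dZ_j\wedge dW_j$ and $\partial_{W_0}=E$. Then $Z_0=\omega_\C(\cdot,E)$, so $Z_0(E_+)=Z_0(-E_-)=1$. Let $\phi$ be the projection that forgets $Z_0$ and $W_0$. We identify its target with $\C^n$ by treating each pair $(Z_j,W_j)$ as in Section \ref{sec:curves}. For real $c$ put
\[
L_c=(\hat C\setminus\{0\})\cap\{Z_0=c\}.
\]
By (a) and the Lagrangian condition, $Z_0$ is a submersion on $\hat C\setminus\{0\}$, and $\phi$ is an immersion on the manifold $L_c$.

The holomorphic Liouville form vanishes on the Lagrangian cone $\hat C$. Hence, on $L_c$,
\[
\phi^*\lambda=d\beta_c,\qquad\beta_c=-\tfrac c2\re W_0.
\]
The image $\phi(L_c)$ is holomorphic in the coordinates $(Z_j,W_j)$, so it is minimal. Being also Lagrangian, it has locally constant angle.

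By (b) and $E\notin\hat C$, the map $\phi$ is injective and nonzero on $L_0$. So $C=\phi(L_0)\cup\{0\}$ is a cone with smooth compact embedded link. This link is a circle bundle over a hyperplane section of $\PP^1\times Q$. The section is connected by the Lefschetz theorem, as $\dim_\C(\PP^1\times Q)\geq2$. Its complement in $\PP^1\times Q$ is $L=L_1$, which is also connected.

By (b), the only double point of $\phi|_L$ comes from $E_+$ and $-E_-$. The values of $\beta=\beta_1$ at these points differ by $\frac12$, so (E) holds.

Since $E\notin\hat C$, the map $(Z_0,\phi)$ is proper on $\hat C$. So, over the annulus $\{\frac12<r<2\}$, the sets $\phi(L_c)$ form a smooth family of graphs over $C$ for $c$ near $0$. Their potentials $g^c$ are smooth in $(x,c)$, and $g^0=0$. For $c>0$ we have $L_c=cL$ and $g^c(x)=c^2g(x/c)$, where $g$ is the potential of $L$. Taylor's formula in $c$ now gives
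\[
g=g_1+g_2+O(r^{-1})
\]
with all derivatives, where $g_j$ is homogeneous of degree $2-j$. Thus $L$ has rate $1$, and (H) holds with $\kappa=1$.

After multiplication by a unit complex number, $L$ and $C$ have phase zero. Finally, $\phi(L)$ has a point of density two, so $C$ is not a plane by the monotonicity formula. Theorem \ref{thm:main} gives the last assertion.
\end{proof}

\begin{thebibliography}{Ye26b}

\bibitem[AS64]{AS} M. Abramowitz and I. A. Stegun, \emph{Handbook of Mathematical Functions}, National Bureau of Standards, 1964.

\bibitem[Buc07]{Buc} J. Buczy\'nski, \emph{Hyperplane sections of Legendrian subvarieties}, arXiv:math/0701590.

\bibitem[CL23]{CL} T. C. Collins and Y. Li, \emph{Uniqueness of some cylindrical tangent cones to special Lagrangians}, Geom. Funct. Anal. \textbf{33} (2023); arXiv:2208.02736.

\bibitem[HL82]{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

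\bibitem[Joy05]{Joy} D. Joyce, \emph{$U(1)$-invariant special Lagrangian $3$-folds. III. Properties of singular solutions}, Adv. Math. \textbf{192} (2005); arXiv:math/0204343.

\bibitem[Li26]{Li} Y. Li, \emph{Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.

\bibitem[MS73]{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem[Sz\'e21]{Sze} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

\bibitem[Ye26a]{Ye1} G. Ye, \emph{Special Lagrangians with cylindrical tangent cones}, arXiv:2604.21114.

\bibitem[Ye26b]{Ye2} G. Ye, \emph{Regularity of exact special Lagrangians near stable cylindrical cones}, arXiv:2612.10329.

\end{thebibliography}

\end{document}
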